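\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mmse}{\operatorname{mmse}}

\begin{document}
\title{Threshold Saturation and the Replica Formula\\ for Pooled Data with Arbitrary Tests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Each of $p$ items has an unknown label, drawn independently from a finite alphabet, and a test passes the labels of $k$ items through a channel. Quantitative group testing (QGT), pooled data, Boolean and threshold group testing, and planted constraint satisfaction all have this form. We consider any fixed prior, pool size and channel, with the number of tests proportional to $p$. We prove that for random pools the mutual information per item converges to the replica-symmetric prediction: the minimum of the Bethe potential over the fixed points of density evolution. We also prove that threshold saturation always holds. At all but countably many sampling ratios, belief propagation on a \textit{spatially coupled} design attains the Bayes-optimal error for every loss, in linear time. Earlier results of the first kind needed a convexity hypothesis or a unique fixed point, and those of the second kind needed finite-dimensional recursions or binary symmetric messages. As consequences, we obtain the limiting mutual information of every sparse stochastic block model, the optimal testing rate for noisy QGT with large pools, and threshold saturation for the matrix-valued state evolution of approximate message passing for pooled data.
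\end{abstract}

\section{Introduction}

In a pooled test, several items are measured together and a single outcome is reported. The outcome is the number of defectives in \textit{quantitative group testing} (QGT), and a histogram of categories in the \textit{pooled data} problem \cite{ERKZJ,SC}. When pools are chosen uniformly at random, message passing algorithms often need many more tests than the optimal estimator does.

Tan, Pascual Cobo and Venkataramanan \cite{TPV} showed that spatially coupled pools narrow this gap. For QGT, they bound the error of approximate message passing (AMP) by the minimizer of a scalar potential. With three or more categories the recursion is no longer scalar, and they analyze a suboptimal algorithm instead. This is one case of a general question about spatial coupling: \emph{does it make message passing Bayes-optimal for every alphabet and every kind of test?} An answer also requires a formula for the Bayes-optimal error, which is a long-standing problem in its own right. We settle both problems for tests with bounded pool size.

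\subsection{Problem Setup}

\paragraph{Pooled tests.} The labels $\beta_1,\dots,\beta_p\in[L]$ are i.i.d.\ with a law $\pi$ of full support. A test on the pool $(j_1,\dots,j_k)$ returns
\[
 y\sim Q(\,\cdot\mid\beta_{j_1},\dots,\beta_{j_k}),
\]
independently of other tests given $\beta$. Here $k\ge2$, and $Q$ is any channel from $[L]^k$ to a standard Borel space. It may be asymmetric or noiseless. Mixtures of test types and smaller pools are covered by including a random type in $y$. The \textit{i.i.d.\ design} with sampling ratio $\delta$ has $\Poi(\delta p)$ tests, each on $k$ independent uniform items. We write $\cD$ for the data, meaning all pools and outcomes. The parameters $L,\pi,k,Q,\delta$ are known and stay fixed as $p\to\infty$.

A \emph{loss} is a function $\ell(x,\hat x)$ that is continuous in an estimate $\hat x$ from a compact metric space. The \emph{risk} of an estimator is $\frac1p\sum_j\E\,\ell(\beta_j,\hat\beta_j)$. Examples are the mean-squared error (MSE) and the fraction of wrong labels.

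\paragraph{Information-theoretic limits.} The cavity method predicts the limit of $I(\beta;\cD)/p$ and of the optimal risk in all such models \cite{ZK}. Montanari \cite{Mon08} studied this model in general and identified the posterior marginals when density evolution has a unique fixed point. The difficult case is that of several fixed points. There, Abbe and Montanari \cite{AM} proved that the limit exists, and Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a \cite{CKPZ} computed it. Both works assume a convexity condition on the channel. That condition fails in basic examples, such as assortative block models.

\paragraph{Efficient algorithms.} On the i.i.d.\ design, belief propagation (BP) reaches the least informative fixed point of density evolution. Its error can be far from optimal. The same happens to AMP with dense pools \cite{ERKZJ,TPSV}, and in related models such barriers are now known to hold against polynomials of high degree \cite{FJSW}. This motivates changing the design.

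\subsection{Message Passing and Spatial Coupling}

A spatially coupled design arranges items in a chain of blocks and draws each pool from nearby blocks. Decoding begins at the ends and moves inward. \emph{Threshold saturation} is the statement that this process reaches the fixed point of smallest potential. It is known for scalar recursions \cite{YJNP14}, for vector recursions that are monotone in each coordinate \cite{YJNP12}, and for binary linear codes over symmetric channels \cite{KRU,KYMP}. For nonbinary codes it has been studied on the erasure channel, where the recursion is finite-dimensional \cite{AG}. For a general pooled test, the state is a probability measure on a simplex and has no symmetry.

\subsection{Main Contributions}

Theorem \ref{thm:sat} proves threshold saturation for every prior and channel. With coupling width $\omega$, BP does at least as well as a fixed point whose potential is within $k\delta H(\pi)/\omega$ of the minimum. Theorem \ref{thm:mi} proves that this minimum is the limiting mutual information of the i.i.d.\ design. Theorem \ref{thm:risk} shows that coupled BP is Bayes-optimal on its own design, and at least as accurate as any estimator on the i.i.d.\ design. To our knowledge, these are the first such results that place no condition on the channel.

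Corollary \ref{cor:qgt} gives an explicit error bound for noisy QGT. Corollary \ref{cor:sbm} determines the mutual information of sparse block models with any number of communities. Theorem \ref{thm:amp} gives the potential bound for the matrix recursion that was left open in \cite{TPV}.

\paragraph{Key technical ideas.} The potential is built from two information functions. Neither need be concave, but both are concave along any segment whose endpoints are ordered by degradation. We arrange the proof so that only such segments occur.

We compare two chains. In one, the ends are helped by known labels and BP starts with no information. In the other, the tests at the ends are deleted and BP starts from the true labels. Both are driven to the minimum potential, from opposite sides. The first gives an upper bound on the mutual information and the second a matching lower bound. We then close the chain into a ring and interpolate to the i.i.d.\ design. By symmetry, all blocks have the same posterior statistics on average. We show that these statistics concentrate, so the derivative along the interpolation tends to zero and its sign is irrelevant.

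\subsection{Other Related Work}

\paragraph{Sources of the techniques.} The shift argument in Section \ref{sec:sat} is adapted from Yedla et al.\ \cite{YJNP14} and Kumar et al.\ \cite{KYMP}. The latter also contains the binary symmetric case of the sign inequality in Lemma \ref{lem:sign}. Using a coupled system to analyze an uncoupled one is due to Giurgiu, Macris and Urbanke \cite{GMU}, and was carried over to dense models in \cite{BDMKLZ}. Their interpolations use convexity. Bracketing the posterior between informed and uninformed BP appears in \cite{MT,Mon08}. Revealing a few labels to remove correlations comes from \cite{Mon08,CKPZ}. Concentration of posterior statistics under a small perturbation was proved in another form in \cite{BP}.

\paragraph{Block models.} Disassortative symmetric models are covered by \cite{CKPZ}, and the symmetric model with two communities by the uniqueness theorem of Yu and Polyanskiy \cite{YP}. Dominguez and Mourrat developed methods intended for the general case. They obtained a one-sided bound \cite{DM1}, and represented the limit, assuming it exists, by an unspecified critical point \cite{DM2}. Kireeva and Mourrat \cite{KM} showed that the concavity used for Gaussian models fails for other channels.

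\paragraph{Group testing.} Coupled sparse designs for QGT were proposed in \cite{MGL}. With sublinearly many defectives, efficient schemes are given in \cite{CGHL} for Boolean tests and in \cite{CHKMRS} for threshold tests. Noisy QGT was recently studied in \cite{LSLM}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Densities.} Logarithms are natural, and $\Delta$ is the simplex of distributions on $[L]$. Let $x\sim\pi$, and let $u$ be an observation of $x$. Its \emph{density} is the law of the posterior $\PP(x=\cdot\mid u)\in\Delta$. The set $\cM$ of densities consists of all probability measures on $\Delta$ with mean $\pi$. It is convex and weakly compact. We write $\bot$ for the density of a useless observation, $\top$ for that of a perfect one, and $h(\mu)=H(x\mid u)$.

Write $\mu\preceq\mu'$ if $\int\phi\,d\mu\le\int\phi\,d\mu'$ for all continuous convex $\phi$. By Blackwell's theorem \cite{Bla}, this holds exactly when there are $a\sim\mu$ and $a'\sim\mu'$ with $\E[a'\mid a]=a$. We may then take the observations to be $u=a$ and $u'=(a,a')$, so that $u$ is a function of $u'$. The order is closed, and monotone sequences converge. The Bayes risk
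\[
 \cR(\mu)=\int\min_{\hat x}\sum_xa(x)\ell(x,\hat x)\,\mu(da)
\]
is continuous and nonincreasing in this order.

\paragraph{Operations.} Let $\mu\circledast\nu$ be the density of two observations that are independent given $x$. An \emph{intensity} is a measure $\zeta=s\nu$ with $s\ge0$ and $\nu\in\cM$. The density of $\Poi(s)$ observations of type $\nu$ is
\[
 \sP(\zeta)=\sum_{j\ge0}e^{-s}\frac{s^j}{j!}\,\nu^{\circledast j}.
\]
Adding a multiple of $\bot$ does not change $\sP(\zeta)$. We compare intensities by padding them in this way to equal mass.

Next, place $x$ in a uniformly random, known position of a test. Fill the other positions with independent labels from $\pi$, each observed with density $\mu$. Let $\sT\mu$ be the density of $x$ given the outcome and these $k-1$ observations. The maps $\circledast,\sP,\sT$ preserve order, as do mixtures.

\paragraph{Information functions.} Let $u,v$ be conditionally independent observations of $x$ with densities $\mu,\nu$. Let $y$ be the outcome of a test on independent labels $x_1,\dots,x_k\sim\pi$, which have observations $u_1,\dots,u_k$ of density $\mu$. Define
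\[
 K(\mu,\nu)=I(x;v\mid u),\qquad
 G(\mu)=I(x_{1:k};y\mid u_{1:k}),\qquad
 \psi(\zeta)=H(\pi)-h(\sP(\zeta)).
\]
We extend $K(\mu,\nu)=h(\mu)-h(\mu\circledast\nu)$ bilinearly. Note that $K(\mu,\bot)=0$, $K(\mu,\top)=h(\mu)$ and $0\le G\le k\log L$. The function $G$ is nonincreasing. By Bayes' rule, all these maps are given by integrals of continuous functions against product measures, so they are weakly continuous.

\begin{lemma}\label{lem:sign}
If $\mu\preceq\mu'$ and $\nu\preceq\nu'$ are densities, then
\begin{equation}\label{eq:sign}
 0\le-K(\mu'-\mu,\nu'-\nu)\le h(\mu)-h(\mu').
\end{equation}
If the intensities $\zeta,\zeta'$ are comparable, and the densities $\mu,\mu'$ are comparable, in either direction, then
\begin{equation}\label{eq:tangent}
 \psi(\zeta')-\psi(\zeta)\le K(\sP(\zeta),\zeta'-\zeta),\qquad
 G(\mu')-G(\mu)\le kK(\mu'-\mu,\sT\mu).
\end{equation}
\end{lemma}

\begin{proof}
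Take $u$ to be a function of $u'$ and $v$ a function of $v'$. By the chain rule,
\begin{equation}\label{eq:cmi}
 -K(\mu'-\mu,\nu'-\nu)=I(x;v'\mid u,v)-I(x;v'\mid u',v)=I(u';v'\mid u,v).
\end{equation}
This lies between $0$ and $I(u';x\mid u)=h(\mu)-h(\mu')$.

Put $\zeta_s=(1-s)\zeta+s\zeta'$ and $\mu_s=(1-s)\mu+s\mu'$. We have
\begin{equation}\label{eq:deriv}
 \frac{d}{ds}\psi(\zeta_s)=K(\sP(\zeta_s),\zeta'-\zeta),\qquad
 \frac{d}{ds}G(\mu_s)=kK(\mu'-\mu,\sT\mu_s).
\end{equation}
The first identity follows by differentiating the series for $\sP$. For the second, $G$ is affine in the density of each $u_i$. Moreover,
\[
 I(x_{1:k};y\mid u_{1:k})=I(x_i;y,u_{-i}\mid u_i)+I(x_{-i};y\mid x_i,u_{-i}),
\]
and the last term does not involve $u_i$. Summing over $i$ gives the identity. The paths $\sP(\zeta_s)$ and $\sT\mu_s$ are monotone in the same directions as $\zeta_s$ and $\mu_s$. By \eqref{eq:sign}, both derivatives are nonincreasing, which gives \eqref{eq:tangent}.
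\end{proof}

For rational $q\in(0,1)^L$, let $\nu_q$ be the density of a $\mathrm{Bernoulli}(q(x))$ observation. With $H_2$ the binary entropy, $K(\mu,\nu_q)=\int f_q\,d\mu$, where $f_q(a)=H_2(a\cdot q)-\sum_xa(x)H_2(q(x))$.

\begin{lemma}\label{lem:dense}
The functions $f_q$ and the affine functions span a dense subspace of $C(\Delta)$. In particular, the numbers $K(\mu,\nu_q)$ determine $\mu\in\cM$.
\end{lemma}

\begin{proof}
For $b\in\mathbb R^L$ and small $s$, the closed span contains $a\mapsto H_2(\frac13+s\,a\cdot b)$. It therefore contains the derivatives at $s=0$. For $j\ge2$ these are nonzero multiples of $(a\cdot b)^j$, since $H_2^{(j)}(\frac13)=-(j-2)!\,[(-1)^j3^{j-1}+(3/2)^{j-1}]$. So it contains all polynomials.
\end{proof}

\section{Spatially Coupled Design for Pooled Tests}

We use the band structure of \cite{TPV}, with pools of size $k$.

\begin{definition}\label{def:sc}
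Let $\Lambda\ge\omega$, and split the items into equal blocks $1,\dots,\Lambda$. For each row $r\in[\Lambda+\omega-1]$, the $(\omega,\Lambda)$ \emph{spatially coupled (SC) design} has $\Poi(\delta p/\Lambda)$ tests. Each position of such a test independently picks a uniform block $c\in\{r-\omega+1,\dots,r\}$ and then a uniform item in it. If $c\notin[\Lambda]$, the position holds a fresh control item with a known label drawn from $\pi$.
\end{definition}

The expected number of tests is $\delta p\,(1+\frac{\omega-1}{\Lambda})$. For QGT and pooled data with additive noise, the controls can be left out, so the pools near the ends are simply smaller.

\subsection{SC-BP Algorithm}

Let $\partial i$ be the pool of test $i$ and $\partial j$ the set of tests containing item $j$. We also write $Q(y\mid\cdot)$ for the likelihood. Starting from $a^0_{j\to i}=\pi$, the algorithm computes
\[
 b^{t+1}_{i\to j}(x)\propto\sum_{x_{\partial i}:\,x_j=x}Q(y_i\mid x_{\partial i})\prod_{j'\in\partial i\setminus j}a^t_{j'\to i}(x_{j'}),
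 \qquad
 a^{t+1}_{j\to i}(x)\propto\pi(x)\prod_{i'\in\partial j\setminus i}b^{t+1}_{i'\to j}(x).
\]
Controls send point masses. After $t$ iterations, SC-BP outputs the Bayes estimate under the belief proportional to $\pi(x)\prod_{i\in\partial j}b^t_{i\to j}(x)$. Each iteration takes $O(p)$ operations in expectation.

\paragraph{Density evolution.} For fixed $t$, the depth-$t$ neighborhoods of any fixed number of items converge in total variation to independent Poisson trees. On these trees, an item in block $c$ has $\Poi(k\delta/\omega)$ further tests from each row $c,\dots,c+\omega-1$. BP computes exact posteriors on trees \cite{RU}. Hence the belief of an item in block $c$ has limiting density $\mu_c^t$, where
\begin{equation}\label{eq:de}
 \mu^{t+1}_c=\sP\Big(\frac1\omega\sum_{r=c}^{c+\omega-1}\zeta(\bar\mu_r^t)\Big),\qquad
 \bar\mu^t_r=\frac1\omega\sum_{c=r-\omega+1}^{r}\mu^t_c,\qquad
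 \zeta(\mu)=k\delta\,\sT\mu .
\end{equation}
Here $\mu^0_c=\bot$ for $c\in[\Lambda]$, and $\mu^t_c=\top$ for all $t$ when $c\notin[\Lambda]$. The sequence increases in $t$ to a limit $\mu_c^\infty$. As $p\to\infty$, the risk of SC-BP tends to $\frac1\Lambda\sum_{c=1}^\Lambda\cR(\mu^t_c)$.

\subsection{Bayes-Optimal Recovery}

\begin{definition}\label{def:pot}
A density $\mu$ is a \emph{fixed point} if $\mu=\sP(k\delta\,\sT\mu)$. Its \emph{Bethe potential} is
\[
 U(\mu)=\psi(k\delta\,\sT\mu)-k\delta K(\mu,\sT\mu)+\delta G(\mu).
\]
Let $V(\delta)$ be the minimum of $U$ over fixed points. A fixed point that attains it is a \emph{minimizer}.
\end{definition}

Iterating from $\bot$ produces a fixed point, and the set of fixed points is compact. So minimizers exist.

\begin{theorem}[Threshold saturation]\label{thm:sat}
For every minimizer $\mu^*$ and every $\omega$, there is a fixed point $\mu^-\preceq\mu^*$ with
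\[
 U(\mu^-)\le V(\delta)+\frac{k\delta H(\pi)}{\omega}
\]
such that $\mu_c^\infty\succeq\mu^-$ for all $\Lambda$ and all $c$.
\end{theorem}

\begin{theorem}[Replica formula]\label{thm:mi}
For every $\pi$, $Q$ and $\delta$, the i.i.d.\ design satisfies
\[
 \lim_{p\to\infty}\frac1pI(\beta;\cD)=V(\delta).
\]
The SC design satisfies $\limsup_{p}|\frac1pI(\beta;\cD)-V(\delta)|\le C(\omega^{-1/2}+\omega/\Lambda)$, where $C=C(k,L,\delta)$.
\end{theorem}

The function $V$ is concave by Lemma \ref{lem:concave} below. It is therefore differentiable outside a countable set, which consists of the first-order phase transitions.

\begin{theorem}[SC-BP is Bayes-optimal]\label{thm:risk}
Suppose that $V$ is differentiable at $\delta>0$. Then the minimizer $\mu^*$ is unique. For every loss and every $\epsilon>0$, the following hold in the limit $p\to\infty$.
\begin{enumerate}
\item For all large $\omega$, every $\Lambda$, and all $t\ge t_0(\omega,\Lambda,\epsilon)$, SC-BP has risk at most $\cR(\mu^*)+\epsilon$.
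\item If $\omega$ and $\Lambda/\omega$ are large, every estimator on the SC design has risk at least $\cR(\mu^*)-\epsilon$.
\item Every estimator on the i.i.d.\ design has risk at least $\cR(\mu^*)$. If each label is also revealed independently with any fixed positive probability, the optimal risk is at most $\cR(\mu^*)$.
\end{enumerate}
\end{theorem}

The revealed labels in part 3 cannot be omitted in general, because $Q$ and $\pi$ may be invariant under a permutation of the labels. The three theorems are proved in Sections \ref{sec:sat}, \ref{sec:mi} and \ref{sec:risk}. We give two applications.

\begin{corollary}[Noisy QGT]\label{cor:qgt}
Let the labels be binary, and let each test return their sum plus $\mathcal N(0,\sigma^2)$ noise, with $\sigma\ge0$. Put $\mathsf s=k/\max(1,\sigma^2)$. The MSE in Theorem \ref{thm:risk} satisfies
\[
 \cR(\mu^*)\le40\,e^{2H(\pi)/\delta}/\mathsf s .
\]
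\end{corollary}

Thus SC-BP with $(2+\epsilon)H(\pi)p/\log\mathsf s$ tests has an error that vanishes as $\mathsf s\to\infty$. The constant $2$ is optimal among non-adaptive designs with pools of at most $k$ items. Indeed, each such test conveys at most $\frac12\log\mathsf s+O(1)$ nats.

\begin{proof}
By Lemma \ref{lem:concave} and Theorem \ref{thm:mi}, $G(\mu^*)=V'(\delta)\le V(\delta)/\delta\le H(\pi)/\delta$. To bound $G(\mu^*)$ from below, we may add noise and assume $\sigma\ge1$.

Given $u_{1:k}$, the labels are independent. Let $v$ be the conditional variance of their sum. Its characteristic function has modulus at most $e^{-2v\sin^2(t/2)}$, so by Fourier inversion its atoms are at most $0.63/\sqrt v$. The noise density sums to at most $1.4$ over any translate of $\mathbb Z$. Hence $y$ has probability density at most $1/\sqrt v$, and the test conveys at least $\frac12\log(v/(18\sigma^2))$ nats.

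Now $v$ is a sum of independent terms in $[0,\frac14]$, with mean $\bar v=k\cR(\mu^*)$. Chebyshev's inequality gives $\PP(v<\bar v/2)\le1/\bar v$. If $\bar v\ge36\sigma^2$, then
\[
 G(\mu^*)\ge\frac{1-1/\bar v}{2}\log\frac{\bar v}{36\sigma^2}\ge\frac12\log\frac{\bar v}{36\sigma^2}-0.01 .
\]
This gives the claim, which is immediate if $\bar v<36\sigma^2$.
\end{proof}

\begin{corollary}[Sparse block models]\label{cor:sbm}
Let $w$ be any symmetric nonnegative $L\times L$ matrix, with largest entry $\bar w$. Given $\beta$, let the graph $\mathcal G$ contain each edge $ij$ independently with probability $w(\beta_i,\beta_j)/p$. For $d>\bar w$, let $V_d$ be the value $V(d)$ for the test with $k=2$ and outcome $\mathrm{Bernoulli}(w(x_1,x_2)/2d)$. Then $\lim_pI(\beta;\mathcal G)/p$ exists and lies in $[V_d-\bar w^2/4d,\,V_d]$. In particular, it equals $\lim_{d\to\infty}V_d$.
\end{corollary}

\begin{proof}
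Given $\beta$, the positive tests $\cD_+$ and the negative tests $\cD_-$ are independent Poisson processes. So $0\le I(\beta;\cD)-I(\beta;\cD_+)\le I(\beta;\cD_-)$. An ordered pair has $\Poi((1-z)d/p)$ negative tests, with $z\le\bar w/2d$. The divergence of this law from $\Poi(d/p)$ is at most $z^2d/p$. Hence $I(\beta;\cD_-)\le p\bar w^2/4d$.

An unordered pair has $\Poi(w/p)$ positive tests. So the multigraph $\cD_+$ can be coupled with $\mathcal G$ to differ in $O(1)$ edges on average, which changes the information by $O(\log p)$. By Theorem \ref{thm:mi}, all limit points lie in the stated interval for every $d$. The length of the interval tends to zero.
\end{proof}

\section{Matrix SC-AMP for Pooled Data}

The proof of Theorem \ref{thm:sat} also applies to the dense design of \cite{TPV}. Let $\bar B$ be the one-hot encoding of $x\sim\pi$, let $Z\sim\mathcal N(0,I_L)$, and let $\sigma>0$. Write
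\[
 \mmse(S)=\E\Cov(\bar B\mid S^{1/2}\bar B+Z),\qquad S(M)=(\sigma^2I+M/\delta)^{-1}.
\]
With inner sampling ratio $\delta$ and noise covariance $\sigma^2I$, the state evolution of matrix SC-AMP in \cite{TPV} is
\[
 M_c^{t+1}=\mmse\Big(\frac1\omega\sum_{r=c}^{c+\omega-1}S\Big(\frac1\omega\sum_{c'=r-\omega+1}^{r}M^t_{c'}\Big)\Big).
\]
It starts from $M_c^0=\Cov(\bar B)$ on $[\Lambda]$, and $M_c^t=0$ elsewhere. Define
\[
 U_{\rm A}(M)=I\big(\bar B;S(M)^{1/2}\bar B+Z\big)-\tfrac12\tr(MS(M))+\tfrac\delta2\log\det\big(I+M/(\delta\sigma^2)\big).
\]
Let $V_{\rm A}$ be its minimum over the fixed points $M=\mmse(S(M))$.

\begin{theorem}\label{thm:amp}
For each $\omega$, there is a fixed point $M^-$ with $U_{\rm A}(M^-)\le V_{\rm A}+1/(2\sigma^2\omega)$ such that $M^--\lim_tM_c^t$ is positive semidefinite for all $\Lambda$ and $c$. Consequently,
\[
 \limsup_{\omega\to\infty}\ \sup_{\Lambda,c}\ \lim_{t\to\infty}\tr M_c^t\le\max\{\tr M:\ M\text{ a fixed point with }U_{\rm A}(M)=V_{\rm A}\}.
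\]
\end{theorem}

\section{Proofs of Theorems \ref{thm:sat} and \ref{thm:amp}}\label{sec:sat}

We prove Theorems \ref{thm:sat} and \ref{thm:mi} with side information, which is needed for Theorem \ref{thm:risk}. Given an intensity $\theta=s\nu$, each item independently receives $\Poi(s)$ extra observations of density $\nu$. Set
\[
 \zeta(\mu)=\theta+k\delta\,\sT\mu,\qquad
 \Gamma(\mu)=\delta G(\mu)+K(\mu,\theta),\qquad
 U(\mu)=\psi(\zeta(\mu))-K(\mu,\zeta(\mu))+\Gamma(\mu).
\]
Then \eqref{eq:de} holds with this $\zeta$. Fixed points solve $\mu=\sP(\zeta(\mu))$, and $V(\delta,\theta)$ is the minimum of $U$ over them. The case $\theta=0$ is Definition \ref{def:pot}. By \eqref{eq:tangent}, comparable densities satisfy
\begin{equation}\label{eq:tangent2}
 \Gamma(\mu')-\Gamma(\mu)\le K(\mu'-\mu,\zeta(\mu)).
\end{equation}

Fix a minimizer $\mu^*$. The \emph{one-sided recursion} holds $\mu^t_c=\mu^*$ for $c\le0$ and applies \eqref{eq:de} at every $c\ge1$.

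\begin{lemma}\label{lem:wave}
There are fixed points $\mu^-\preceq\mu^*\preceq\mu^+$ with $U(\mu^\pm)\le U(\mu^*)+k\delta H(\pi)/\omega$ and the following properties. Started from $\bot$, the one-sided recursion converges to a profile that is everywhere $\succeq\mu^-$. Started from $\top$, it converges to a profile that is everywhere $\preceq\mu^+$.
\end{lemma}

\begin{proof}
Start from $\bot$. The update preserves order and fixes the constant profile $\mu^*$. By induction, $\mu_c^t$ is $\preceq\mu^*$, nondecreasing in $t$, and nonincreasing in $c$. Starting from $\top$ reverses all three relations. The rest of the proof covers both cases.

Let $\mu_c$ be the limit as $t\to\infty$. For all $c\in\mathbb Z$, put $\zeta_c=\frac1\omega\sum_{r=c}^{c+\omega-1}\zeta(\bar\mu_r)$. The sequences $\mu_c$ and $\zeta_c$ are monotone in the same direction. For $c\le-\omega$ they equal $\mu^*$ and $\zeta^*=\zeta(\mu^*)$. As $c\to\infty$, they converge to some $\mu_\infty$ and to $\zeta_\infty=\zeta(\mu_\infty)$. Since $\mu_c=\sP(\zeta_c)$ for $c\ge1$, the limit $\mu_\infty$ is a fixed point. We take it as $\mu^-$ or $\mu^+$. It remains to bound its potential.

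Write $d\mu_c=\mu_{c+1}-\mu_c$ and $d\zeta_c=\zeta_{c+1}-\zeta_c$. By \eqref{eq:tangent},
\begin{equation}\label{eq:w1}
 \psi(\zeta_{c+1})-\psi(\zeta_c)\le K(\sP(\zeta_c),d\zeta_c)\le K(\mu_c,d\zeta_c).
\end{equation}
The last step is an equality for $c\ge1$. For $c\le0$ it follows from \eqref{eq:sign}, because $\sP(\zeta_c)-\mu_c=\sP(\zeta_c)-\sP(\zeta^*)$ has the same direction as $d\zeta_c$. By \eqref{eq:tangent2},
\begin{equation}\label{eq:w2}
 \Gamma(\mu_\infty)-\Gamma(\mu^*)\le\sum_rK(\bar\mu_{r+1}-\bar\mu_r,\zeta(\bar\mu_r))=\sum_cK(d\mu_c,\zeta_c).
\end{equation}
The rearrangement is valid because $|K(d\mu_c,\nu)|\le|h(\mu_{c+1})-h(\mu_c)|$ for every density $\nu$, and these bounds sum to at most $H(\pi)$. Bilinearity gives
\[
 K(\mu_{c+1},\zeta_{c+1})-K(\mu_c,\zeta_c)=K(\mu_c,d\zeta_c)+K(d\mu_c,\zeta_c)+K(d\mu_c,d\zeta_c).
\]
Summing this over $c$ and using \eqref{eq:w1} and \eqref{eq:w2}, we obtain
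\begin{equation}\label{eq:w3}
 U(\mu_\infty)-U(\mu^*)\le-\sum_cK(d\mu_c,d\zeta_c).
\end{equation}
Finally, $d\zeta_c=\frac{k\delta}{\omega}(\sT\bar\mu_{c+\omega}-\sT\bar\mu_c)$. By \eqref{eq:sign}, the right side of \eqref{eq:w3} is at most $\frac{k\delta}{\omega}\sum_c|h(\mu_{c+1})-h(\mu_c)|\le k\delta H(\pi)/\omega$.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:sat}.} The SC recursion has the value $\top$ outside $[\Lambda]$. By induction on $t$, it dominates the one-sided recursion started from $\bot$. Now apply Lemma \ref{lem:wave}. \qed

\paragraph{Proof of Theorem \ref{thm:amp}.} Replace densities by matrices $0\le M\le\Cov(\bar B)$ in the reversed semidefinite order. Replace intensities by matrices $S$ in the usual semidefinite order. Take $\sP=\mmse$, $\zeta(M)=S(M)$, and
\[
 K(M,S)=\tfrac12\tr(MS),\quad
 \psi(S)=I(\bar B;S^{1/2}\bar B+Z),\quad
 \Gamma(M)=\tfrac\delta2\log\det\big(I+M/(\delta\sigma^2)\big).
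\]
Both updates are continuous and preserve order. The sign in \eqref{eq:sign} holds because the product of two positive semidefinite matrices has nonnegative trace. We have $\nabla\Gamma(M)=\frac12S(M)$, and $\nabla\psi(S)=\frac12\mmse(S)$ by the matrix I-MMSE identity \cite{RPD}. The tangent inequalities for $\psi$ and $\Gamma$ follow as in Lemma \ref{lem:sign}.

These are the properties used to reach \eqref{eq:w3}. Now $\|d\zeta_c\|_{\rm op}\le1/(\sigma^2\omega)$ and $\sum_c|\tr dM_c|\le\tr\Cov(\bar B)\le1$. So all sums converge, and the right side of \eqref{eq:w3} is at most $1/(2\sigma^2\omega)$. The comparison with the finite chain is unchanged. The last claim follows by compactness. \qed

\section{Proof of Theorem \ref{thm:mi}}\label{sec:mi}

\subsection{Concavity of the Minimum Potential}

\begin{lemma}\label{lem:concave}
Let $\mu$ be a fixed point at $(\delta,\theta)$, with potential $U(\mu)$. Suppose that $\delta'\ge\delta$ and $\theta'\succeq\theta$, or that both relations are reversed. Then
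\begin{equation}\label{eq:super}
 V(\delta',\theta')\le U(\mu)+(\delta'-\delta)G(\mu)+K(\mu,\theta'-\theta).
\end{equation}
Hence $V$ is concave and Lipschitz in $\delta$, and along each ray $\theta+s\nu$. Every minimizer $\mu$ gives the supergradients $G(\mu)$ and $K(\mu,\nu)$, respectively.
\end{lemma}

\begin{proof}
Let $\zeta'(\cdot)$ and $\Gamma'$ denote the maps at $(\delta',\theta')$. Put $\zeta^0=\zeta(\mu)$, $\mu^t=\sP(\zeta^t)$ and $\zeta^{t+1}=\zeta'(\mu^t)$. Then $\mu^0=\mu$, and $\zeta^1$ is comparable with $\zeta^0$. So both sequences are monotone, and $\mu^t$ converges to a fixed point at $(\delta',\theta')$.

Let $W_t=\psi(\zeta^t)-K(\mu^t,\zeta^t)+\Gamma'(\mu^t)$. By \eqref{eq:tangent} and \eqref{eq:tangent2},
\[
 W_{t+1}-W_t\le K(\mu^t,\zeta^{t+1}-\zeta^t)-K(\mu^{t+1},\zeta^{t+1})+K(\mu^t,\zeta^t)+K(\mu^{t+1}-\mu^t,\zeta^{t+1})=0 .
\]
The right side of \eqref{eq:super} equals $W_0$, and $\lim_tW_t\ge V(\delta',\theta')$.
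\end{proof}

\subsection{Two Chains}

Fix $\theta$ and omit it from the notation. The \emph{open chain} keeps only the rows $\omega,\dots,\Lambda$ of the SC design, so it has no controls. The \emph{ring} has rows $1,\dots,\Lambda$, with block indices taken modulo $\Lambda$. Write $F^{\rm sc},F^{\rm op},F^{\rm ring},F^{\rm iid}$ for $I(\beta;\cD)/p$ in the four designs. A test adds at most $k\log L$ nats. The SC design and the ring each add $O(\omega p/\Lambda)$ tests to the open chain, so
\begin{equation}\label{eq:close}
 |F^{\rm sc}-F^{\rm op}|+|F^{\rm ring}-F^{\rm op}|=O(\omega/\Lambda).
\end{equation}

The derivative of $I(\beta;\cD)$ with respect to the mean of a Poisson number of observations is the information added by one more of them. Thus, in either chain,
\[
 \frac{dF}{d\delta}=\frac1\Lambda\sum_rI(\beta;y_r\mid\cD),
\]
where $y_r$ is a new test from row $r$, together with its pool. Since $y_r$ is independent of $\cD$ given $\beta$, each term increases when data are discarded and decreases when labels are revealed.

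In the SC design, keep only the data in the depth-$t$ neighborhoods of the items in the new pool. These are asymptotically independent trees, so the $r$th term is at most $G(\bar\mu_r^t)+o(1)$. Let $t\to\infty$ and use Theorem \ref{thm:sat}. This gives
\begin{equation}\label{eq:upper}
 \limsup_p\frac{dF^{\rm sc}}{d\delta}\le G(\mu^-)+O(\omega/\Lambda).
\end{equation}

In the open chain, reveal instead all labels at depth $t$ from the new pool. The data outside the neighborhoods then say nothing further about the roots. The root densities follow \eqref{eq:de} started from $\top$, with the tests of the missing rows removed. By induction, this recursion is dominated by the one-sided recursion started from $\top$. Lemma \ref{lem:wave} gives
\begin{equation}\label{eq:lower}
 \liminf_p\frac{dF^{\rm op}}{d\delta}\ge G(\mu^+)-O(\omega/\Lambda).
\end{equation}

Apply these bounds at each ratio $z\in[0,\delta]$. Put $a=\omega^{-1/2}$. By \eqref{eq:super} and Lemma \ref{lem:wave}, the fixed points $\mu^\pm$ at ratio $z$ satisfy
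\[
 G(\mu^-)\le\frac{V(z)-V(z-a)}{a}+O(a)\quad(z\ge a),\qquad
 G(\mu^+)\ge\frac{V(z+a)-V(z)}{a}-O(a).
\]
Since $V$ is Lipschitz, each difference quotient integrates to $V(\delta)-V(0)+O(a)$. At ratio zero, $F=\psi(\theta)=V(0)$. The derivatives are bounded, so Fatou's lemma applied to \eqref{eq:upper} and \eqref{eq:lower} gives
\[
 \limsup_pF^{\rm sc}\le V(\delta)+O(a+\omega/\Lambda),\qquad
 \liminf_pF^{\rm op}\ge V(\delta)-O(a+\omega/\Lambda).
\]
By \eqref{eq:close}, all of $F^{\rm sc}$, $F^{\rm op}$ and $F^{\rm ring}$ are asymptotically within $O(\omega^{-1/2}+\omega/\Lambda)$ of $V(\delta)$.

\subsection{From the Ring to the i.i.d.\ Design}

Fix $\omega$ and $\Lambda$. For $\tau\in[0,1]$ and $s\ge0$, take ring tests at ratio $\tau\delta$, i.i.d.\ tests at ratio $(1-\tau)\delta$, and side intensity $\theta+s\top$. Let $F(\tau,s)$ be the mutual information per item. Rotating the blocks and permuting items within a block preserve the model. So the posterior of every item has the same density, which we call $m(\tau,s)$. It increases with $s$.

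\begin{lemma}\label{lem:self}
For every $\epsilon>0$ there is $\gamma>0$ such that the following holds for each $\eta\in(0,1)$ and all large $p$, uniformly in $\tau,s\in[0,1]$. Suppose that
\begin{equation}\label{eq:good}
 h(m(\tau,s))-h(m(\tau,s+\eta))\le\gamma .
\end{equation}
Let $y$ be a new test on independent uniform items from any given blocks $c_1,\dots,c_k$. Then $|I(\beta;y\mid\cD)-G(m(\tau,s))|\le\epsilon$.
\end{lemma}

The proof is in Appendix \ref{app:self}. The derivative $\partial_\tau F$ is $\delta$ times the difference between the information in a new ring test and that in a new i.i.d.\ test. Both are mixtures of the tests in Lemma \ref{lem:self}. So $|\partial_\tau F|\le2\delta\epsilon$ when \eqref{eq:good} holds, and $|\partial_\tau F|\le\delta k\log L$ always.

The left side of \eqref{eq:good} is nonnegative and integrates over $s$ to at most $\eta\log L$. For each $\tau$, the condition therefore fails on a set of measure at most $\eta\log L/\gamma$. Also $0\le\partial_sF\le\log L$. Averaging over $s\in[0,\epsilon]$, with $\epsilon<1$, gives for large $p$
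\[
 |F^{\rm ring}-F^{\rm iid}|\le2\epsilon\log L+2\delta\epsilon+\frac{\delta k\eta\log^2L}{\gamma\epsilon}.
\]
Let $p\to\infty$, then $\eta\to0$, then $\epsilon\to0$. We get $F^{\rm ring}-F^{\rm iid}\to0$.

If $\Lambda$ does not divide $p$, delete fewer than $\Lambda$ items and their tests from the i.i.d.\ design, and adjust the mean number of tests by $O(\Lambda)$. This changes the information by $O(\Lambda)$. Finally, let $\Lambda\to\infty$ and then $\omega\to\infty$. \qed

\section{Proof of Theorem \ref{thm:risk}}\label{sec:risk}

In this section, minimizers are taken at $\theta=0$ unless stated otherwise.

\begin{lemma}\label{lem:strict}
If $V$ is differentiable at $\delta>0$, then any two comparable minimizers are equal.
\end{lemma}

\begin{proof}
Let $\mu\preceq\mu'$ be minimizers, and put $\nu=\sT\mu$ and $\nu'=\sT\mu'$. By Lemma \ref{lem:concave}, $G(\mu)=V'(\delta)=G(\mu')$. Since $G$ is monotone, it is constant on the segment between them. By \eqref{eq:deriv} at the two endpoints, $K(\mu'-\mu,\nu'-\nu)=0$.

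The difference $\mu'-\mu$ is a Poisson mixture of the differences $(\nu')^{\circledast j}-\nu^{\circledast j}$. By \eqref{eq:sign}, each contributes a nonpositive amount. The term $j=1$ therefore gives $K(\nu'-\nu,\nu'-\nu)=0$.

Let $\varrho$ be a martingale coupling of $\nu$ and $\nu'$. Let $(a,a')$ and $(b,b')$ be two conditionally independent observations of this kind. Their joint law has density $\langle a',b'\rangle=\sum_xa'(x)b'(x)/\pi(x)$ with respect to $\varrho\otimes\varrho$. By \eqref{eq:cmi}, $a'$ and $b'$ are independent given $(a,b)$. This means that
\[
 \langle a',b'\rangle\langle a,b\rangle=\langle a',b\rangle\langle a,b'\rangle
\]
almost everywhere for $\varrho\otimes\varrho$. By continuity, the identity holds on $\operatorname{supp}\varrho\times\operatorname{supp}\varrho$. Taking $(b,b')=(a,a')$ gives equality in the Cauchy--Schwarz inequality, so $a=a'$. Hence $\nu=\nu'$ and $\mu=\mu'$.
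\end{proof}

Enumerate the densities of Lemma \ref{lem:dense} as $\nu_1,\nu_2,\dots$. Consider a sequence of designs indexed by $n$. With side intensity $\theta$, let $F_n(\theta)$ be the mutual information per item, and let $m_n(\theta)$ be the posterior density of a uniform item. The optimal risk is $\cR(m_n(\theta))$.

Call the sequence \emph{admissible} if $F_n(\theta)\to V(\delta,\theta)$ for every finite nonnegative combination $\theta$ of the $\nu_i$. Both sides are Lipschitz in the coefficients, so it is enough to check rational ones. By Theorem \ref{thm:mi}, i.i.d.\ designs with $p\to\infty$ are admissible. So are SC designs with $\omega_n\to\infty$ and $\Lambda_n/\omega_n\to\infty$, provided that $p_n$ grows fast enough.

\begin{lemma}\label{lem:identify}
Every admissible sequence has a subsequence and a minimizer $\mu^\circ$ with the following properties. Along the subsequence, $m_n(0)$ converges to a density $\preceq\mu^\circ$. For each $s>0$, all limit points of $m_n(s\top)$ are $\succeq\mu^\circ$.
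\end{lemma}

\begin{proof}
For each $N$, choose $\theta_N=\sum_{i\le N}s_i\nu_i$, with $0<s_i<N^{-2}$, at which all partial derivatives $\partial V/\partial s_i$ exist. Almost every choice works, since $V$ is concave in each $s_i$. Let $\mu_N$ be a minimizer at $\theta_N$.

The derivative $\partial F_n/\partial s_i=K(m_n(\theta),\nu_i)$ is nonincreasing in $s_i$. Derivatives of convergent concave functions converge wherever the limit is differentiable. So Lemma \ref{lem:concave} gives
\[
 \lim_nK(m_n(\theta_N),\nu_i)=K(\mu_N,\nu_i),\qquad i\le N .
\]
Pass to a subsequence along which $m_n(0)\to m$ and $m_n(\theta_N)\to m^N$ for every $N$. Take a limit point $(m',\mu^\circ)$ of $(m^N,\mu_N)$. The mass of $\theta_N$ is at most $1/N$, so $\mu^\circ$ is a minimizer at $\theta=0$ by continuity. Lemma \ref{lem:dense} gives $m'=\mu^\circ$. Both claims now follow from $m_n(0)\preceq m_n(\theta_N)\preceq m_n(s\top)$, which holds for $N\ge1/s$.
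\end{proof}

\paragraph{Achievability.} Let $\mu^*$ be any minimizer, and let $\mu^-_\omega$ be given by Theorem \ref{thm:sat}. As $\omega\to\infty$, every limit point of $\mu_\omega^-$ is a minimizer that is $\preceq\mu^*$. By Lemma \ref{lem:strict}, $\mu^-_\omega\to\mu^*$. Since $\cR(\mu_c^\infty)\le\cR(\mu^-_\omega)$, this proves part 1.

\paragraph{Uniqueness.} Let $\mu^*$ and $\mu^{**}$ be minimizers. The full data are at least as informative as a neighborhood. So for fixed $(\omega,\Lambda)$, each limit point as $p\to\infty$ of the posterior density of a uniform item dominates $\frac1\Lambda\sum_c\mu_c^\infty$. This average dominates the densities $\mu^-_\omega$ obtained from both minimizers.

Choose an admissible SC sequence with $m_n(0)$ within $1/n$ of such a limit point, in a metric for $\cM$. Every limit point of $m_n(0)$ then dominates both $\mu^*$ and $\mu^{**}$. By Lemma \ref{lem:identify}, both are $\preceq\mu^\circ$. By Lemma \ref{lem:strict}, both equal $\mu^\circ$.

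\paragraph{Optimal risk.} We now have $\mu^\circ=\mu^*$ for every admissible sequence. If part 2 or part 3 failed, it would fail by a fixed margin along some admissible sequence. This contradicts Lemma \ref{lem:identify}, because $\cR$ is continuous and nonincreasing, and the intensity $s\top$ reveals each label with probability $1-e^{-s}$. \qed

\section{Discussion and Future Directions}

For bounded pools, the mutual information, the optimal risk and the performance of SC-BP are all described by one fixed point, whatever the test channel. Spatial coupling therefore removes the gap between BP and optimal inference in every such model.

Several questions remain. The pool size is fixed as $p\to\infty$, so we do not determine how the number of tests for dense SC-AMP scales with $p$, as asked in \cite{TPV}. Theorem \ref{thm:amp} concerns the state evolution recursion, and we do not prove that this recursion tracks the matrix algorithm on Bernoulli designs. Our designs also have Poisson item degrees, which leave a small fraction of items untested. Treating prescribed degrees would require a different interpolation, and would open the way to exact recovery and to nonbinary LDPC codes.

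\appendix
\section{Proof of Lemma \ref{lem:self}}\label{app:self}

Write $m=m(\tau,s)$, and let $N=p/\Lambda$ be the block size. Let $a_j$ be the posterior of $\beta_j$ given $\cD$, and let $\hat m_c$ be the empirical law of the $a_j$ in block $c$. By symmetry, $\E\hat m_c=m$. All information terms are conditional on the indices of the items involved.

\paragraph{Step 1: the posterior of a random pool is nearly a product.} Raising $s$ by $\eta$ reveals $\Poi(\eta p)$ independent uniform items. For large $p$, there are at least $k$ of them with probability at least $\frac12$. So for independent uniform $j_1,\dots,j_k\in[p]$, condition \eqref{eq:good} gives
\[
 I(\beta_{j_i};\beta_{j_1},\dots,\beta_{j_{i-1}}\mid\cD)\le2\gamma,\qquad i\le k .
\]
The sum over $i$ is the expected divergence of the joint posterior from $a_{j_1}\otimes\dots\otimes a_{j_k}$. Conditioning each $j_i$ to lie in block $c_i$ multiplies this bound by at most $\Lambda^k$.

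The information conveyed by $Q$ is a uniformly continuous function of the input law. Let $g(a_1,\dots,a_k)$ be its value at a product law. By Pinsker's inequality, for small $\gamma$,
\begin{equation}\label{eq:product}
 \Big|I(\beta;y\mid\cD)-\E\int g\,d\hat m_{c_1}\cdots d\hat m_{c_k}\Big|\le\epsilon/2 .
\end{equation}

\paragraph{Step 2: a variance bound.} Let $A=\log\PP(\beta\mid\cD)$, evaluated at the true labels. We show that $\Var A=O(p)$, uniformly over bounded intensities.

For any set $S$ of items and any data $\cD'$, we have $\PP[-\log\PP(\beta_S\mid\cD')>|S|\log L+z]\le e^{-z}$. Hence $\log\PP(\beta_S\mid\cD')$ has second moment $O(1+|S|^2)$. If $\cD''$ extends $\cD'$ by observations that involve only $S$, then
\begin{equation}\label{eq:ratio}
 \frac{\PP(\beta\mid\cD'')}{\PP(\beta\mid\cD')}=\frac{\PP(\beta_S\mid\cD'')}{\PP(\beta_S\mid\cD')}.
\end{equation}

View $A$ as a function of the labels and of an independent Poisson process. Each point of the process records the type, pool and noise variable of one observation. The Efron--Stein inequality and the Poisson Poincar\'e inequality \cite{LP} give
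\[
 \Var A\le\sum_j\E(A-A_j)^2+\int\E(D_oA)^2\,\lambda(do).
\]
Here $A_j$ is any function that does not depend on $\beta_j$, $D_oA$ is the change caused by adding the point $o$, and $\lambda$ is the mean measure of the process. It has mass $O(p)$, and $\E(D_oA)^2$ is $O(1)$ on average by \eqref{eq:ratio}.

Take $A_j=\log\PP(\beta_{-j}\mid\cD_{-j})$, where $\cD_{-j}$ omits all outcomes involving $j$. Then $A-A_j$ is $\log\pi(\beta_j)$ plus the logarithm of a ratio \eqref{eq:ratio}, with $S$ the union of the pools containing $j$. Since $\E|S|^2=O(1)$, the variance bound follows.

\paragraph{Step 3: the empirical laws concentrate.} Fix a block $c$ and a density $\nu_q$ from Lemma \ref{lem:dense}. Let $W$ consist of $\Poi(\eta N)$ observations of type $\nu_q$ on uniform items of block $c$. Define
\[
 J=\E\big[\log\PP(\beta\mid\cD,W)-\log\PP(\beta\mid\cD)\,\big|\,\cD\big].
\]
This is the information in $W$ at the realized value of $\cD$. Step 2 applies to both logarithms, so $\Var J=O(p)$. The information in conditionally independent observations is subadditive, so
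\[
 J\le\eta N\int f_q\,d\hat m_c .
\]

On the other hand, $W$ can be simulated from the labels revealed when $s$ is raised by $\eta$. Increase the intensity of $W$ from $0$ to $\eta$ and integrate the derivative of the information. With \eqref{eq:sign} and \eqref{eq:good}, this gives
\[
 \E J\ge\eta N\,K(m(\tau,s+\eta),\nu_q)\ge\eta N\,\big(K(m,\nu_q)-\gamma\big).
\]
Thus $\int f_q\,d\hat m_c-J/(\eta N)$ is nonnegative and has mean at most $\gamma$. It follows that
\begin{equation}\label{eq:conc}
 \E\Big|\int f_q\,d\hat m_c-\int f_q\,dm\Big|\le2\gamma+O\big(\eta^{-1}p^{-1/2}\big).
\end{equation}
The same bound holds for each coordinate function $a\mapsto a(x)$. Indeed, $\int a(x)\,d\hat m_c$ is the conditional expectation of the fraction of labels equal to $x$ in block $c$, and so has variance at most $1/N$.

By Lemma \ref{lem:dense}, $g$ is uniformly within $\epsilon/8$ of a finite linear combination of products, with one such function in each argument. This combination does not depend on $\gamma$ or $\eta$. Apply \eqref{eq:conc} to each factor. For small $\gamma$ and large $p$, the expectation in \eqref{eq:product} is then within $\epsilon/2$ of $\int g\,dm^{\otimes k}=G(m)$. \qed

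\end{document}
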